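\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ds}{\mathsf d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ms}{(X,\ds,\mm)}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\mathcal P}
\newcommand{\E}{\mathcal E}
\newcommand{\MCP}{{\rm MCP}}
\newcommand{\CD}{{\rm CD}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\geo}{{\rm Geo}}
\newcommand{\e}{{\rm e}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
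\newcommand{\av}[1]{\frac1{\mm(#1)}\int_{#1}}

\title{\Large\bf Non-branching geodesics and Wasserstein barycenters\\ beyond RCD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that geodesics do not branch in any metric measure space which has the measure contraction property $\MCP(K,N)$ and whose slope is uniformly convex and uniformly smooth. This covers every infinitesimally Hilbertian $\MCP(K,N)$ space, and it contains Deng's theorem for $\RCD(K,N)$ spaces. The proof uses first order calculus only.

The result takes the form of a H\"older inequality between four points, which passes to Gromov--Hausdorff limits. In particular, limits of reversible Finsler manifolds with ${\rm Ric}_N\ge K$ and bounded ellipticity are non-branching. We obtain stable classes of non-branching spaces, which together contain all closed reversible Finsler manifolds, and on which the Wasserstein barycenter problem is well posed.
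\end{abstract}

\tableofcontents

\section{Introduction}
We pursue two aims. The first is to show that a very weak lower Ricci curvature bound rules out branching geodesics, as soon as the infinitesimal norms of the space do not degenerate. The second is to deduce that the Wasserstein barycenter problem is well posed on large classes of non-Riemannian spaces which are closed under limits. This introduction explains the background and states the results. General references are \cite{Villani} for optimal transport and \cite{BB} for analysis on metric spaces.

Throughout, a metric measure space $\ms$ is a complete separable geodesic space with more than one point, endowed with a Borel measure which has full support and is finite on bounded sets. We always take $K\in\R$ and $1<N<\infty$.

\subsection*{Barycenters and branching geodesics}
Let $(\pr_2(X),W_2)$ be the Wasserstein space over $X$, and let $\Omega$ be a probability measure on it with finite variance. A \emph{Wasserstein barycenter} of $\Omega$ is a minimizer of
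\[
\nu\mapsto\int W_2^2(\mu,\nu)\,\d\Omega(\mu).
\]
After the work of Agueh--Carlier \cite{AC} on $\R^n$ and of Kim--Pass \cite{KP} on Riemannian manifolds, Han, Liu and Zhu \cite{HLZ} solved this problem on $\RCD$ spaces. Outside that setting, the uniqueness of the barycenter rests on the existence of optimal maps \cite[\S4.2]{HLZ}. Under a synthetic Ricci bound, such maps are obtained by \emph{assuming} that geodesics do not branch, at least almost everywhere \cite{CH,CM}.

Recall that $X$ is \emph{non-branching} if two geodesics $[0,1]\to X$ which agree on $[0,t]$ for some $t>0$ coincide. This is itself a property of barycenters. The quantity
\[
\E(z\,|\,x,y):=\tfrac12\ds^2(x,z)+\tfrac12\ds^2(z,y)-\tfrac14\ds^2(x,y)\ \ge 0
\]
vanishes exactly when $z$ is a barycenter of $\frac12\delta_x+\frac12\delta_y$, and non-branching means that $y$ is then determined by $x$ and $z$.

Rajala and Sturm \cite{RS} proved that $\RCD(K,\infty)$ spaces are \emph{essentially} non-branching, which is a statement about almost every geodesic in a transport between absolutely continuous measures. Whether \emph{all} geodesics are non-branching was for a long time open even for Ricci limit spaces. Deng \cite{Deng} settled this for $\RCD(K,N)$ spaces, building on Colding--Naber \cite{CN}. His proof relies on the linear heat flow, Bochner's inequality and second order calculus. These tools are missing in the two main non-Riemannian situations:
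\begin{itemize}
\item on Finsler manifolds and their limits, the condition $\CD(K,N)$ of Lott--Sturm--Villani \cite{LV,Sturm} may hold, but the heat flow is not linear;
\item on sub-Riemannian spaces such as the Heisenberg group, $\CD(K,N)$ fails, and only the measure contraction property $\MCP(K,N)$ of Ohta \cite{Ohta} and Sturm \cite{Sturm} is available \cite{Juillet}.
\end{itemize}

Some infinitesimal assumption is necessary, because $(\R^2,\|\cdot\|_\infty)$ is a branching $\CD(0,2)$ space. Ours is the metric form of the uniform convexity and smoothness used in Finsler analysis by Ohta--Sturm \cite{OS}. Denote the slope of a Lipschitz function $g$ by
\[
|\d g|(x):=\limsup_{y\to x}\frac{|g(y)-g(x)|}{\ds(x,y)}.
\]

\begin{definition}[$\kappa$-elliptic space]
Let $\kappa\ge1$. We call $\ms$ \emph{$\kappa$-elliptic} if for all Lipschitz functions $f,g$ we have, $\mm$-a.e.,
\begin{equation}\label{eq:ell}
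2\kappa^{-1}|\d g|^2\le|\d(f+g)|^2+|\d(f-g)|^2-2|\d f|^2\le2\kappa|\d g|^2 .
\end{equation}
\end{definition}

Infinitesimally Hilbertian $\MCP(K,N)$ spaces are $1$-elliptic (Proposition \ref{prop:hilb}). Every closed reversible Finsler manifold is $\kappa$-elliptic for some $\kappa$. No smallness of $\kappa-1$ is required in what follows.

\begin{theorem}[Quantitative non-branching, \S\ref{ss:main}]\label{th:main}
For every $K,N$, $\kappa\ge1$ and $R>0$ there are $C>0$ and $\alpha\in(0,\frac12]$ with the following property. If $\ms$ is a $\kappa$-elliptic $\MCP(K,N)$ space, and $x,z,y_1,y_2\in X$ have mutual distances less than $R$, then
\begin{equation}\label{eq:NB}
\ds(y_1,y_2)\le C\,\big(\E(z\,|\,x,y_1)+\E(z\,|\,x,y_2)\big)^{\alpha}.\tag{NB}
\end{equation}
In particular $X$ is non-branching.
\end{theorem}

\begin{corollary}\label{cor:hilb}
Every infinitesimally Hilbertian $\MCP(K,N)$ space is non-branching, and so is every $\kappa$-elliptic $\CD(K,N)$ space.
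\end{corollary}

Here we use that $\CD(K,N)$ implies $\MCP(K,N)$ \cite{Rajala}. Deng's non-branching theorem is the intersection of the two cases, and we do not use it.

The idea of the proof is the following.
\begin{quote}
\emph{Instead of following small balls along a geodesic, we measure the set where two excess functions are small at the same time.}
\end{quote}
Suppose that geodesics from $o$ to two different points $a_1,a_2$, equidistant from $o$, share an initial segment. Let $E_s$ be the set of points, away from $o$, where both excesses $\ds(o,\cdot)+\ds(\cdot,a_i)-\ds(o,a_i)$ are at most of order $s$. When $E_s$ is contracted towards $a_1$, all of its mass must leave $E_s$, since $a_1\notin E_s$ for small $s$. The outgoing flux is quadratic in the gradients of the excesses, so a Caccioppoli inequality controls it. As a result, $\mm(E_s)$ decays faster than any power of $s$. This is impossible, since $E_s$ contains a ball of radius comparable to $s$.

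Several ingredients are classical. The superharmonicity of the excess goes back to Abresch--Gromoll \cite{AG}, and averaged bounds for it are central in \cite{CN}. We obtain such a bound by Moser's method \cite{Moser}. The Laplacian comparison follows Gigli \cite{Gigli}, and the Poincar\'e inequality follows von Renesse \cite{vR}. The new step is Proposition \ref{prop:key}.

\subsection*{Stable classes beyond RCD}
The Barycenter-Curvature-Dimension condition ${\rm BCD}$ of \cite{HLZ} was meant to give a stable framework for barycenters which is larger than $\RCD$. Han and Liu \cite{HL} have since shown that ${\rm BCD}(K,N)$ is equivalent to $\RCD(K,N)$. They also addressed a problem of Ambrosio \cite[\S9]{Ambrosio}, who asked for a stable, non-Riemannian class of essentially non-branching spaces. They obtain one by allowing an error smaller than $\frac12\log2$ in the ${\rm BCD}$ inequality, and it contains normed spaces which are small smooth perturbations of Euclidean ones.

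As observed in \cite{HL}, no single closed class of essentially non-branching spaces can contain all smooth Finsler models. To include more of them, Han and Liu suggest prescribing lower bounds for $\E(z|x,y_1)+\E(z|x,y_2)$. They note that such bounds hold for smooth strongly convex norms and, by Deng's theorem and compactness, for $\RCD(K,N)$ spaces. Theorem \ref{th:main} provides these bounds in terms of $K,N,\kappa$ alone.

\begin{theorem}[Stability and barycenters, Theorems \ref{th:stab} and \ref{th:bary}]
For all $K,N,\kappa$ there is a class $\mathcal N(K,N,\kappa)$ of $\MCP(K,N)$ spaces with the following properties.
\begin{itemize}
\item[{\bf A.}] It is closed under pointed measured Gromov--Hausdorff convergence.
\item[{\bf B.}] It contains all $\kappa$-elliptic $\MCP(K,N)$ spaces. Among these are all $\RCD(K,N)$ spaces and all complete $\kappa$-elliptic reversible Finsler manifolds with ${\rm Ric}_N\ge K$.
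\item[{\bf C.}] Its members are non-branching. On each of them, any $\Omega$ with finite variance which gives positive mass to the absolutely continuous measures has exactly one Wasserstein barycenter.
\end{itemize}
\end{theorem}

In finite dimension this answers Ambrosio's question with non-branching in place of essential non-branching, and every closed reversible Finsler manifold with a smooth measure belongs to one of the classes.

\bigskip
\noindent{\bf Organization of the paper:} Section \ref{s:pre} sets up the first order calculus. Section \ref{s:excess} contains the estimate for two excess functions. Section \ref{s:nb} applies it twice, first to obtain a Poincar\'e inequality and then to prove Theorem \ref{th:main}. Section \ref{s:bary} treats stability, examples and Wasserstein barycenters.

\section{Geodesics and first order calculus}\label{s:pre}
We write $\geo(X)$ for the space of constant speed minimizing geodesics on $[0,1]$, and $\e_t(\gamma)=\gamma_t$. For a ball $B=B_r(x)$ we put $cB=B_{cr}(x)$. The distance function from a set $A$ is $\ds_A$.

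\subsection{Measure contraction property}
We use Ohta's definition \cite{Ohta}. For $K>0$ it implies $\MCP(0,N)$, so we may assume $K\le0$. Put $\mathsf s(\ell)=\sinh\big(\ell\sqrt{-K/(N-1)}\big)$ if $K<0$, and $\mathsf s(\ell)=\ell$ if $K=0$.

\begin{definition}[$\MCP(K,N)$ condition]
The space $\ms$ satisfies $\MCP(K,N)$ if, for every $y\in X$ and every Borel set $S$ with $0<\mm(S)<\infty$, there is a measure $\Pi$ on $\geo(X)$, concentrated on geodesics ending at $y$, such that $(\e_0)_\sharp\Pi=\mm|_S$ and
\[
(\e_t)_\sharp\Big((1-t)\Big[\frac{\mathsf s((1-t)\ds(\gamma_0,y))}{\mathsf s(\ds(\gamma_0,y))}\Big]^{N-1}\Pi\Big)\le\mm\qquad\forall t\in[0,1).
\]
\end{definition}

We have $\sinh(ta)\ge t^{1+a}\sinh a$ for $t\in[0,1]$ and $a\ge0$. So if $S\subset B_R(y)$, then
\begin{equation}\label{eq:MC}
(\e_t)_\sharp\Pi\le(1-t)^{-n}\mm,\qquad n=n(R):=N+R\sqrt{(N-1)|K|}.
\end{equation}
We refer to \eqref{eq:MC} as \emph{contraction with exponent $n$ up to radius $R$}. It is the only form of the condition that we use. It gives
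\begin{equation}\label{eq:doub}
\mm(B_{tr}(y))\ge t^n\,\mm(B_r(y))\qquad\text{for }0<t\le1,\ r\le R.
\end{equation}
Thus $\mm$ is locally doubling and $X$ is proper. One can also contract towards a compact set (compare \cite{CH}).

\begin{lemma}\label{lem:set}
Let $A\subset X$ be compact and non-empty, and let $S=\{\ds_A<R\}$. There is a measure $\Pi$ on $\geo(X)$ which satisfies $(\e_0)_\sharp\Pi=\mm|_S$ and \eqref{eq:MC}, and such that for $\Pi$-a.e.\ $\gamma$ the point $\gamma_1$ is a nearest point to $\gamma_0$ in $A$.
\end{lemma}

\begin{proof}
Suppose first that $A=\{a_1,\dots,a_k\}$. Let $V_j$ be the set of points of $S$ whose nearest point of lowest index is $a_j$. A geodesic from $x\in V_j$ to $a_j$ stays in $V_j$. Indeed, for $z$ on it we have $\ds(z,a_l)\ge\ds(x,a_l)-\ds(x,z)\ge\ds(z,a_j)$, and the last inequality is strict for $l<j$. So the measure $\Pi_j$ which contracts $V_j$ to $a_j$ satisfies $(\e_t)_\sharp\Pi_j\le(1-t)^{-n}\mm|_{V_j}$, and $\Pi=\sum_j\Pi_j$ works.

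In general, take increasing finite sets $A_k\subset A$ with dense union. Then $\ds_{A_k}\downarrow\ds_A$ uniformly. The corresponding measures have bounded mass and are concentrated on a fixed compact subset of $\geo(X)$. Any weak limit point has the required properties.
\end{proof}

\subsection{Elliptic spaces}
For each $x$, the map $g\mapsto|\d g|(x)$ is a seminorm on the functions which are Lipschitz near $x$. Let $\d g(x)$ be the class of $g$ in the associated normed space. If $\Phi$ is of class $C^1$, Taylor's formula gives the chain rule $\d\,\Phi(g_1,\dots,g_k)=\sum_j\partial_j\Phi\,\d g_j$ at every point.

Assume that $X$ is $\kappa$-elliptic, and consider finitely many Lipschitz functions. Apply \eqref{eq:ell} to their rational linear combinations and pass to the limit. For $\mm$-a.e.\ $x$, the norm then satisfies \eqref{eq:ell} on the whole span of their differentials. For $\omega,\eta$ in this span we put
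\[
\pa\eta\omega:=\lim_{t\to0}\frac{|\omega+t\eta|^2-|\omega|^2}{2t}.
\]
Thus $\pa{\d g}{\d f}$ stands for $\d g(\nabla f)$. It is a measurable function of $x$, and in general it is not linear in $f$.

\begin{lemma}\label{lem:alg}
The limit above exists and is linear in $\eta$. Moreover $|\pa\eta\omega|\le|\eta||\omega|$, $\pa\omega\omega=|\omega|^2$, $\pa\eta{-\omega}=-\pa\eta\omega$, and
\begin{align}
\pa{\omega-\omega'}{\omega}-\pa{\omega-\omega'}{\omega'}&\ge\kappa^{-1}|\omega-\omega'|^2,\label{eq:mon}\\
|\pa\eta\omega-\pa\eta{\omega'}|&\le\kappa|\eta|\,|\omega-\omega'|,\label{eq:lip}\\
0\le1-\pa{\omega'}\omega&\le\tfrac\kappa2|\omega-\omega'|^2\qquad\text{if }|\omega|=|\omega'|=1.\label{eq:unit}
\end{align}
\end{lemma}

\begin{proof}
Let $Q=\frac12|\cdot|^2$. By \eqref{eq:ell}, the function $Q(\omega+t\eta)-\frac{t^2}{2\kappa}|\eta|^2$ is convex in $t$, and $Q(\omega+t\eta)-\frac{\kappa t^2}2|\eta|^2$ is concave in $t$. Hence the convex function $Q$ has two-sided directional derivatives, so it is differentiable, and
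\begin{equation}\label{eq:taylor}
\tfrac1{2\kappa}|\eta|^2\le Q(\omega+\eta)-Q(\omega)-\pa\eta\omega\le\tfrac\kappa2|\eta|^2 .
\end{equation}
The three unnumbered properties follow from the definition. The choice $\eta=\omega'-\omega$ in \eqref{eq:taylor} gives \eqref{eq:unit}. Adding to it the same inequality with $\omega,\omega'$ exchanged gives \eqref{eq:mon}. Finally, three applications of \eqref{eq:taylor} yield
\begin{align*}
Q(\omega')+\pa{\omega+\eta-\omega'}{\omega'}&\le Q(\omega+\eta)\\
&\le Q(\omega')+\pa{\omega-\omega'}{\omega'}+\pa\eta\omega+\tfrac\kappa2\big(|\omega-\omega'|^2+|\eta|^2\big).
\end{align*}
Replacing $\eta$ by $t\eta$ and optimizing over $t\in\R$, we get \eqref{eq:lip}.
\end{proof}

The next proposition is needed only to deduce Corollary \ref{cor:hilb} from Theorem \ref{th:main}. Under a Poincar\'e inequality, its first assertion is due to Cheeger \cite{Cheeger}.

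\begin{proposition}\label{prop:hilb}
On an $\MCP(K,N)$ space, the slope of a Lipschitz function $g$ agrees $\mm$-a.e.\ with its minimal weak upper gradient. In particular, an infinitesimally Hilbertian $\MCP(K,N)$ space is $1$-elliptic.
\end{proposition}

\begin{proof}
Let $H\le|\d g|$ be the minimal weak upper gradient, let $x$ be a Lebesgue point of $H$, and fix $\theta\in(0,\frac12)$. For $y$ with $0<\ell:=\ds(x,y)<1$, let $\Pi$ contract $S=B_{\theta\ell}(x)$ to $y$, with $n=n(2)$. On the time interval $[0,1-\theta]$ the normalization of $\Pi$ is a test plan, and its curves stay in $B_{3\ell}(x)$. Therefore
\[
\frac{|g(y)-g(x)|}\ell\le3\theta\,{\rm Lip}(g)+(1+\theta)\Big(H(x)+\frac{\theta^{-n}}{\mm(S)}\int_{B_{3\ell}(x)}|H-H(x)|\,\d\mm\Big).
\]
By \eqref{eq:doub}, the term containing the integral tends to $0$ as $y\to x$. Letting then $\theta\to0$ gives $|\d g|(x)\le H(x)$. The second assertion follows because, on an infinitesimally Hilbertian space, minimal weak upper gradients satisfy the parallelogram identity $\mm$-a.e.\ \cite[\S4.3]{Gigli}.
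\end{proof}

\subsection{Laplacian comparison}
Since $X$ is geodesic, $|\d\ds_A|=1$ everywhere outside a non-empty compact set $A$.

\begin{lemma}\label{lem:lap}
Let $X$ be $\kappa$-elliptic and satisfy contraction with exponent $n$ up to radius $R$. Let $A$ be compact and non-empty. For every Lipschitz $\varphi\ge0$ with compact support in $\{0<\ds_A<R\}$,
\[
\int\pa{\d\varphi}{-\d\ds_A}\,\d\mm\le n\int\frac\varphi{\ds_A}\,\d\mm .
\]
\end{lemma}

\begin{proof}
Put $\omega=-\d\ds_A$. Let $x\notin A$ be a point at which Lemma \ref{lem:alg} applies to $\ds_A$ and $\varphi$, and let $\gamma$ be a geodesic from $x$ to a nearest point of $A$. Let $L$ be a limit point of $(\varphi(\gamma_t)-\varphi(x))/(t\,\ds_A(x))$ as $t\downarrow0$. Computing difference quotients of $-\ds_A+b\varphi$ along $\gamma$, we find
\[
1+bL\le|\omega+b\,\d\varphi|(x)\qquad\forall b\in\R,
\]
with equality at $b=0$. So $L=\pa{\d\varphi}\omega(x)$.

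Take $\Pi$ from Lemma \ref{lem:set}. By \eqref{eq:MC},
\[
\int\frac{\varphi(\gamma_t)-\varphi(\gamma_0)}t\,\d\Pi\le\frac{(1-t)^{-n}-1}t\int\varphi\,\d\mm .
\]
Dominated convergence gives $\int\ds_A\pa{\d\varphi}\omega\,\d\mm\le n\int\varphi\,\d\mm$. We apply this to $\varphi/\ds_A$, and note that $\ds_A\pa{\d(\varphi/\ds_A)}\omega=\pa{\d\varphi}\omega+\varphi/\ds_A$.
\end{proof}

\section{Two excess functions}\label{s:excess}
In this section $X$ is a $\kappa$-elliptic $\MCP$ space, and $n$ is a contraction exponent up to radius $100$. No Poincar\'e inequality is used yet.

\subsection{Setting}\label{ss:set}
Fix $\tau\in(0,1)$ and non-empty compact sets $O,A_1,A_2$ such that
\[
\ds(O,A_1)=\ds(O,A_2)=1,\qquad\sigma:=\min\{1,\ds(A_1,A_2)\}>0,
\]
where the distance between two sets is the minimal distance between their points. Define
\[
f:=\ds_O,\qquad h:=1-f,\qquad u_i:=f+\ds_{A_i}-1\ge0,
\]
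\[
w:=u_1+u_2+(\tau-f)_+^2,\qquad E_s:=\{w\le s\}.
\]
The last term in $w$ keeps $E_s$ away from $O$. We work in the bounded open set
\[
\mathcal U:=\{\tau/2<f<1,\ u_1+u_2<1\}.
\]
On $\mathcal U$ we have $0<h\le\ds_{A_i}=h+u_i<2$. The differentials $\omega_0:=\d f$ and $\omega_i:=-\d\ds_{A_i}$ have norm one there, and $\d u_i=\omega_0-\omega_i$. For Lipschitz $\varphi\ge0$ with compact support in $\mathcal U$, Lemma \ref{lem:lap} gives
\begin{equation}\label{eq:lap}
\int\pa{\d\varphi}{\omega_i}\,\d\mm\le n\int\frac\varphi h\,\d\mm\quad(i=1,2),\qquad
-\int\pa{\d\varphi}{\omega_0}\,\d\mm\le\frac{2n}\tau\int\frac\varphi h\,\d\mm .
\end{equation}

Let $\lambda\ge1$ be a parameter, and put
\[
\nn:=h^{-\lambda-1}\,\mm|_{\mathcal U},\qquad s_0:=\sigma\Big(\frac\tau{1000\lambda}\Big)^2 .
\]
\emph{In this section the constants $C$ depend only on $n,\kappa,\tau$. They do not depend on $\lambda$, on $s$, or on the sets $O,A_1,A_2$.}

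Let $0<s\le s_0$ and $x\in E_s$. From $\sigma\le\ds_{A_1}(x)+\ds_{A_2}(x)\le2h(x)+s$ we get
\begin{equation}\label{eq:h}
\sigma/4\le h(x)\le1 .
\end{equation}
In particular $E_s$ is compact. We call
\[
B=B_\rho(x),\qquad x\in E_s,\quad\rho=\sqrt{s\,h(x)},
\]
an \emph{$s$-ball}. It satisfies $\rho\le\sqrt s\le\tau/1000$ and, by \eqref{eq:h}, $100\rho\le h(x)/(5\lambda)$. On $100B$ we therefore have $f\ge\tau-101\sqrt s>\tau/2$ and $u_1+u_2\le s+400\sqrt s<1$, as well as
\begin{equation}\label{eq:comp}
\Big|\frac h{h(x)}-1\Big|\le\frac1{5\lambda}.
\end{equation}
So $100B\subset\mathcal U$. Moreover, on $100B$ each of the functions $h$, $h^{-\lambda}$ and $h^{-\lambda-1}$ is within a factor $2$ of its value at $x$.

\subsection{The main estimate}
We begin with an inequality of Caccioppoli type.

\begin{lemma}\label{lem:cacc}
Let $0<s\le s_0$, let $B=B_\rho(x)$ be an $s$-ball, and let $U=u_i+s$ with $i\in\{1,2\}$. For every $q\ge1$ and every Lipschitz $\psi$ with compact support in $100B$,
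\begin{equation}\label{eq:cacc}
\int\psi^2U^{-q-1}|\d U|^2\,\d\mm\le C\int\big(|\d\psi|^2+\rho^{-2}\psi^2\big)U^{1-q}\,\d\mm ,
\end{equation}
with $C$ independent of $q$.
\end{lemma}

\begin{proof}
Take $\varphi=\psi^2U^{-q}$ and add the two inequalities in \eqref{eq:lap}. On $100B$ we have $1/h\le2s/\rho^2\le2U/\rho^2$. Hence
\[
\int\big(\pa{\d\varphi}{\omega_i}-\pa{\d\varphi}{\omega_0}\big)\,\d\mm\le C\rho^{-2}\int\psi^2U^{1-q}\,\d\mm .
\]
Since $\d U=\omega_0-\omega_i$, by \eqref{eq:mon} and \eqref{eq:lip} the integrand on the left is at least
\[
\frac q\kappa\psi^2U^{-q-1}|\d U|^2-2\kappa|\psi|U^{-q}|\d\psi||\d U|
\ \ge\ \frac1{2\kappa}\psi^2U^{-q-1}|\d U|^2-2\kappa^3U^{1-q}|\d\psi|^2 .\qedhere
\]
\end{proof}

The point of the next statement is the arbitrarily large factor $\lambda$ on its left side.

\begin{proposition}[Main estimate]\label{prop:key}
For every $\lambda\ge1$ and $0<s\le s_0$ there is a countable family of pairwise disjoint $s$-balls $B_j$ such that
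\begin{equation}\label{eq:key}
\lambda\,\nn(E_{s/2})\le C\sum_j\nn(B_j).
\end{equation}
\end{proposition}

\begin{proof}
Put $G:=|\d u_1|^2+|\d u_2|^2$.

\paragraph{Step 1: the flux towards $A_1$.} By \eqref{eq:unit}, $\mm$-a.e.\ in $\mathcal U$ we have
\[
0\le1-\pa{\omega_0}{\omega_1}\le\tfrac\kappa2G,\qquad
1-\pa{\omega_2}{\omega_1}\le\tfrac\kappa2|\d u_1-\d u_2|^2\le\kappa G .
\]
Now $\d w=(\omega_0-\omega_1)+(\omega_0-\omega_2)-2(\tau-f)_+\,\omega_0$. Paired with $\omega_1$, these three terms give at most $0$, $\kappa G$ and $\kappa G$ respectively. So
\begin{equation}\label{eq:flux}
\pa{\d w}{\omega_1}\le2\kappa G .
\end{equation}

Let $\Phi:=(1-w/s)_+^2$ and $\varphi:=h^{-\lambda}\Phi$, extended by zero outside $E_s$. This is a Lipschitz function with compact support in $\mathcal U$, and
\[
\d\varphi=\lambda h^{-\lambda-1}\Phi\,\omega_0-\frac2s\,h^{-\lambda}(1-w/s)_+\,\d w .
\]
On $E_s$ we have $\lambda/h\le4\lambda/\sigma\le1/s$. Together with \eqref{eq:flux}, this gives
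\[
\pa{\d\varphi}{\omega_1}\ge\lambda h^{-\lambda-1}\Phi-\frac{5\kappa}s\,h^{-\lambda}G\qquad\mm\text{-a.e.\ on }E_s .
\]
We insert this in the first inequality of \eqref{eq:lap}. Since $\Phi\le1$, and $\Phi\ge\frac14$ on $E_{s/2}$, we obtain
\begin{equation}\label{eq:step1}
\frac\lambda4\,\nn(E_{s/2})\le n\,\nn(E_s)+\frac{5\kappa}s\int_{E_s}h^{-\lambda}G\,\d\mm .
\end{equation}

\paragraph{Step 2: covering.} By the $5r$-covering lemma there are pairwise disjoint $s$-balls $B_j=B_{\rho_j}(x_j)$ such that the balls $5B_j$ cover $E_s$. By \eqref{eq:doub} and \eqref{eq:comp},
\[
\nn(E_s)\le C\sum_j\nn(B_j).
\]
Apply \eqref{eq:cacc} with $q=1$ and a $\rho_j^{-1}$-Lipschitz cut-off which equals $1$ on $5B_j$ and vanishes outside $6B_j$. As $u_i+s\le2s$ on $E_s$, we get
\[
\int_{E_s\cap5B_j}G\,\d\mm\le C\,\frac{s^2}{\rho_j^2}\,\mm(B_j)=C\,\frac s{h(x_j)}\,\mm(B_j).
\]
Using \eqref{eq:comp} once more,
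\[
\frac1s\int_{E_s}h^{-\lambda}G\,\d\mm\le C\sum_jh(x_j)^{-\lambda-1}\mm(B_j)\le C\sum_j\nn(B_j).
\]
With \eqref{eq:step1}, this proves \eqref{eq:key}.
\end{proof}

\section{Non-branching}\label{s:nb}
We first let $s\to0$ in the main estimate. This excludes branching on a set of positive measure, and so yields a Poincar\'e inequality. The latter allows us to iterate the main estimate.

\subsection{Almost everywhere uniqueness of geodesics}

\begin{lemma}\label{lem:null}
In the setting of \S\ref{ss:set}, the set $\{u_1=u_2=0,\ f>0\}$ is $\mm$-negligible.
\end{lemma}

\begin{proof}
Since $\tau$ is arbitrary, it suffices to prove $\mm(E_0)=0$. Fix $\lambda$ larger than the constant $C$ in \eqref{eq:key}. Every $s$-ball lies in the closed $\sqrt s$-neighbourhood $E_s'$ of $E_s$, so
\[
\lambda\,\nn(E_0)\le C\,\nn(E_s').
\]
The sets $E'_s$ decrease to $E_0$ as $s\downarrow0$, because $w$ is continuous. By \eqref{eq:h} they have finite $\nn$-measure for small $s$. Hence $\lambda\,\nn(E_0)\le C\,\nn(E_0)<\infty$, which forces $\nn(E_0)=0$. As $E_0\subset\mathcal U$, we get $\mm(E_0)=0$.
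\end{proof}

\begin{proposition}\label{prop:ae}
Let $X$ be a $\kappa$-elliptic $\MCP(K,N)$ space and let $y\in X$. For $\mm$-a.e.\ $x$ there is only one geodesic from $x$ to $y$.
\end{proposition}

\begin{proof}
Let $S$ be a closed ball centered at $y$. For $t\in(0,1)$, the compact set $\{\gamma_t:\gamma\in\geo(X),\ \gamma_0\in S,\ \gamma_1=y\}$ is contained in $S$, and by \eqref{eq:MC} its measure is at least $(1-t)^n\mm(S)$ for a suitable $n$. Letting $t\to0$, we see that $\mm$-a.e.\ $x\ne y$ is an interior point of a geodesic ending at $y$.

Suppose that such a point $x$ is joined to $y$ by two different geodesics. Write $\Sigma_b=\{\ds(\cdot,y)=b\}$. There is a rational $b\in(0,\ds(x,y))$ such that the two geodesics meet $\Sigma_b$ at different points $p_1,p_2$. There is also a rational $b'>\ds(x,y)$ such that $x$ lies on a geodesic from a point of $\Sigma_{b'}$ to $y$. Choose disjoint closed balls $D_1\ni p_1$ and $D_2\ni p_2$, with rational radii and with centers in a fixed countable dense set. Put $O=\Sigma_{b'}$ and $A_i=\Sigma_b\cap D_i$. Then
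\[
\ds(O,A_i)=b'-b=\ds_O(x)+\ds_{A_i}(x)\quad(i=1,2),\qquad\ds_O(x)>0 .
\]
After dividing the metric by $b'-b$, the point $x$ belongs to the negligible set of Lemma \ref{lem:null}. Only countably many triples $(O,A_1,A_2)$ occur, so the proof is complete.
\end{proof}

\begin{corollary}[Poincar\'e inequality]\label{cor:PI}
Let $X$ and $n$ be as in Section \ref{s:excess}. For every ball $B$ of radius $r\le10$ and every Lipschitz function $g$, with mean value $g_B$ on $B$,
\[
\av B|g-g_B|\,\d\mm\le2^{2n+1}\,r\,\av{2B}|\d g|\,\d\mm .
\]
\end{corollary}

\begin{proof}
We repeat the argument of \cite{vR}. The set of pairs joined by more than one geodesic is $\sigma$-compact, and it is $\mm\otimes\mm$-negligible by Proposition \ref{prop:ae}. For the other pairs $x,y\in B$, the geodesic $\gamma^{xy}$ lies in $2B$, and $|g(x)-g(y)|\le2r\int_0^1|\d g|(\gamma^{xy}_t)\,\d t$. By uniqueness, the measure which contracts $B$ to $y$ is the image of $\mm|_B$ under $x\mapsto\gamma^{xy}$. So for $t\le\frac12$,
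\[
\int_B|\d g|(\gamma_t^{xy})\,\d\mm(x)\le2^n\int_{2B}|\d g|\,\d\mm .
\]
For $t\ge\frac12$ we use $\gamma_t^{xy}=\gamma_{1-t}^{yx}$ and integrate in $y$ instead. We conclude by averaging over $B\times B$ and applying \eqref{eq:doub}.
\end{proof}

\subsection{Weak Harnack inequality}
We use two standard facts. Both hold for balls $B$ of radius $\rho\le\frac1{1000}$, with constants $\chi>1$ and $c_n,C_n>0$ depending only on $n$.
\begin{itemize}
\item \emph{Sobolev inequality} (\cite[\S5]{HK}, \cite[Chapter 4]{BB}), a consequence of \eqref{eq:doub} and Corollary \ref{cor:PI}: if $g$ is Lipschitz and vanishes outside $2B$, then
\[
\Big(\av{2B}|g|^{2\chi}\,\d\mm\Big)^{1/\chi}\le C_n\,\av{2B}\big(\rho^2|\d g|^2+g^2\big)\,\d\mm .
\]
\item \emph{John--Nirenberg inequality} (\cite[Chapter 3]{BB}), a consequence of \eqref{eq:doub}: if the mean of $|g-g_{B'}|$ over $B'$ is at most $M$ for all balls $B'\subset10B$, then the mean of $\exp(c_n|g-g_{2B}|/M)$ over $2B$ is at most $C_n$.
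\end{itemize}

\begin{lemma}\label{lem:harnack}
In the setting of \S\ref{ss:set}, there is $\Lambda=\Lambda(n,\kappa,\tau)\ge1$ such that, for $0<s\le s_0$ and every $s$-ball $B$,
\[
\mm(B\cap E_{\Lambda s})\ge\tfrac12\mm(B).
\]
\end{lemma}

\begin{proof}
Let $B=B_\rho(x)$ and $U=u_i+s$. We run Moser's argument on \eqref{eq:cacc}. All constants depend only on $n,\kappa,\tau$.

A ball $B'\subset10B$ may be taken to have radius $r\le20\rho$. Apply \eqref{eq:cacc} with $q=1$ and a cut-off between $2B'$ and $3B'$. This gives $\int_{2B'}|\d\log U|^2\,\d\mm\le Cr^{-2}\mm(B')$. By Corollary \ref{cor:PI}, the mean oscillation of $\log U$ on $B'$ is at most $C$. The John--Nirenberg inequality then provides $p_0=p_0(n,\kappa,\tau)>0$ with
\begin{equation}\label{eq:JN}
\Big(\av{2B}U^{p_0}\,\d\mm\Big)\Big(\av{2B}U^{-p_0}\,\d\mm\Big)\le C .
\end{equation}

Next let $p_k=p_0\chi^k$ and $B^k=(1+2^{-k})B$. Let $\psi_k$ be a $2^{k+1}\rho^{-1}$-Lipschitz cut-off between $B^{k+1}$ and $B^k$. Apply the Sobolev inequality to $\psi_kU^{-p_k/2}$, and \eqref{eq:cacc} with $q=p_k+1$. With norms taken with respect to $\mm/\mm(2B)$, we find
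\[
\|U^{-1}\|_{L^{p_{k+1}}(B^{k+1})}\le\big(C\,4^k(1+p_k)^2\big)^{1/p_k}\,\|U^{-1}\|_{L^{p_k}(B^k)} .
\]
The product of these factors converges. Since $U$ is continuous and $\mm$ has full support, it follows that $U(x)^{-1}\le C\|U^{-1}\|_{L^{p_0}(2B)}$. Combining this with \eqref{eq:JN} and $U(x)\le2s$, we get
\[
\av Bu_i^{p_0}\,\d\mm\le Cs^{p_0}.
\]
By Chebyshev's inequality there is $\Lambda'=\Lambda'(n,\kappa,\tau)$ such that $\mm(B\cap\{u_i>\Lambda's\})\le\frac14\mm(B)$ for $i=1,2$. Finally $(\tau-f)_+^2\le(\sqrt s+\rho)^2\le4s$ on $B$. So $\Lambda=2\Lambda'+4$ works.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:main}

\begin{proposition}\label{prop:norm}
Let $X$ and $n$ be as in Section \ref{s:excess}. There are $C>0$ and $\beta\in(0,1)$, depending only on $n$ and $\kappa$, such that the following holds. If $\epsilon>0$ and
\[
\ds(o,a_1)=\ds(o,a_2)=1,\qquad\ds(o,z)\ge\tfrac13,\qquad\sum_{i=1}^2\big(\ds(o,z)+\ds(z,a_i)-1\big)\le\epsilon,
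\]
then $\ds(a_1,a_2)\le C\epsilon^\beta$.
\end{proposition}

\begin{proof}
We may assume $a_1\ne a_2$. We use the setting of \S\ref{ss:set} with $O=\{o\}$, $A_i=\{a_i\}$ and $\tau=\frac13$. Then $w(z)\le\epsilon$ and $\ds(a_1,a_2)\le2\sigma$.

\paragraph{Step 1: upper bound for $\nn(E_s)$.} By Lemma \ref{lem:harnack} and \eqref{eq:comp}, every $s$-ball satisfies $\nn(B)\le8\,\nn(B\cap E_{\Lambda s})$. The balls in Proposition \ref{prop:key} are disjoint, so
\[
\lambda\,\nn(E_{s/2})\le C_1\,\nn(E_{\Lambda s})\qquad\text{for }0<s\le s_0 .
\]
The constants $C_1\ge1$ and $\Lambda$ do not depend on $\lambda$. We may therefore choose
\[
\theta:=\frac1{2\Lambda},\qquad\lambda:=C_1\theta^{-n-1}.
\]
From now on $\lambda$ depends only on $n$ and $\kappa$, and $s_0=c\,\sigma$ with $c=c(n,\kappa)>0$. We have $\nn(E_{\theta s})\le\theta^{n+1}\nn(E_s)$ for $s\le s_0$. By iteration and \eqref{eq:h},
\begin{equation}\label{eq:upper}
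\nn(E_s)\le\Big(\frac s{\theta s_0}\Big)^{n+1}\nn(E_{s_0})\le C\,s^{n+1}\,\sigma^{-n-\lambda-2}\,\mm(B_1(o)),\qquad0<s\le s_0 .
\end{equation}

\paragraph{Step 2: lower bound.} Put $\beta:=1/(n+\lambda+2)$. If $6\epsilon>s_0$, then $\sigma\le\min\{1,C\epsilon\}\le(C\epsilon)^\beta$, and we are done. So let $6\epsilon\le s_0$. The function $w$ is $5$-Lipschitz, hence $B_\epsilon(z)\subset E_{6\epsilon}\subset B_1(o)$. Since $h\le1$, \eqref{eq:doub} gives
\[
\nn(E_{6\epsilon})\ge\mm(B_\epsilon(z))\ge(\epsilon/2)^n\,\mm(B_2(z))\ge(\epsilon/2)^n\,\mm(B_1(o)).
\]
Comparing with \eqref{eq:upper} at $s=6\epsilon$, we obtain $\sigma^{n+\lambda+2}\le C\epsilon$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $n=n(100R)$ be as in \eqref{eq:MC}, and take $\beta$ from Proposition \ref{prop:norm}. Let $\eta>0$ satisfy $\E(z|x,y_1)+\E(z|x,y_2)\le\eta^2$. It suffices to prove
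\begin{equation}\label{eq:goal}
\ds(y_1,y_2)\le C(n,\kappa)\,R^{1-\beta}\eta^\beta ,
\end{equation}
since \eqref{eq:NB} then holds with $\alpha=\beta/2$. We may assume $\eta\le R$.

Write $a=\ds(x,z)$, $b_i=\ds(z,y_i)$ and $D_i=\ds(x,y_i)$, and assume $D:=D_1\le D_2$. From
\[
4\,\E(z|x,y_i)=(a-b_i)^2+(a+b_i)^2-D_i^2\ge(a-b_i)^2+(a+b_i-D_i)^2
\]
we get $|a-b_i|\le2\eta$ and $0\le a+b_i-D_i\le2\eta$. Hence $|D_i-2a|\le4\eta$ and $D_2-D\le8\eta$. If $D\le12\eta$, then $\ds(y_1,y_2)\le32\eta$ and \eqref{eq:goal} holds.

Otherwise $a\ge D/2-2\eta\ge D/3$. Let $y_2'$ be the point at distance $D$ from $x$ on a geodesic from $x$ to $y_2$. Then $\ds(y_2,y_2')\le8\eta$ and
\[
a+\ds(z,y_2')-D\le(a+b_2-D_2)+2(D_2-D)\le18\eta .
\]
The space $(X,\ds/D,\mm)$ is $\kappa$-elliptic and satisfies contraction with exponent $n$ up to radius $100$. Proposition \ref{prop:norm}, with $\epsilon=20\eta/D$, gives $\ds(y_1,y_2')\le CD^{1-\beta}\eta^\beta$. This proves \eqref{eq:goal}.

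Finally, let two geodesics $\gamma,\gamma'$ agree on $[0,t_0]$. For $t\le\min\{t_0,\frac12\}$, the point $\gamma_t$ is a midpoint both of $\gamma_0,\gamma_{2t}$ and of $\gamma_0,\gamma'_{2t}$. So $\gamma_{2t}=\gamma'_{2t}$ by \eqref{eq:NB}. After finitely many repetitions we get $\gamma=\gamma'$.
\end{proof}

\section{Wasserstein barycenter beyond RCD spaces}\label{s:bary}

\subsection{Stability in measured Gromov--Hausdorff topology}

\begin{definition}
We denote by $\mathcal N(K,N,\kappa)$ the class of $\MCP(K,N)$ spaces which satisfy \eqref{eq:NB} for every $R>0$, with the constants $C(K,N,\kappa,R)$ and $\alpha(K,N,\kappa,R)$ of Theorem \ref{th:main}.
\end{definition}

\begin{theorem}[Stability]\label{th:stab}
The class $\mathcal N(K,N,\kappa)$ consists of non-branching spaces, contains all $\kappa$-elliptic $\MCP(K,N)$ spaces, and is closed under pointed measured Gromov--Hausdorff convergence. In particular, every limit of $\kappa$-elliptic $\CD(K,N)$ spaces is a non-branching $\CD(K,N)$ space.
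\end{theorem}

\begin{proof}
The first two assertions were proved in \S\ref{ss:main}. The conditions $\MCP(K,N)$ and $\CD(K,N)$ are stable, see \cite[\S6]{Ohta} and \cite{LV,Sturm,Villani}. Four points of a limit space with mutual distances less than $R$ are limits of four points with the same property in the approximating spaces. Both sides of \eqref{eq:NB} are continuous functions of the six distances, so the inequality passes to the limit.
\end{proof}

\begin{example}[Finsler manifolds]
Let $(M,F)$ be a complete connected reversible Finsler manifold with a smooth positive measure. By \cite{OhtaF}, it satisfies $\CD(K,N)$ if ${\rm Ric}_N\ge K$. By Rademacher's theorem, the slope of a Lipschitz function is a.e.\ the dual norm $F^*$ of its differential. So $M$ is $\kappa$-elliptic whenever the fiberwise Hessian $g^*$ of $\frac12(F^*)^2$ satisfies
\[
\kappa^{-1}F^*(\eta)^2\le g^*_\omega(\eta,\eta)\le\kappa F^*(\eta)^2\qquad\text{for all }\omega,\eta\in T_x^*M,\ \omega\ne0,\ x\in M.
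\]
All limits of such manifolds, collapsed or not, are thus non-branching. No bound on the flag curvature, or on derivatives of $F$ along $M$, is needed. If $M$ is closed and $N>\dim M$, then suitable $K$ and $\kappa$ exist by compactness.
\end{example}

\begin{example}[Sub-Riemannian manifolds]
Sub-Riemannian manifolds are infinitesimally Hilbertian for every Radon measure \cite{LLP}. Those which satisfy $\MCP(K,N)$, such as the Heisenberg group \cite{Juillet}, therefore belong to $\mathcal N(K,N,1)$, and so do their limits. On the other hand, Mietton and Rizzi \cite{MR} discovered that sub-Riemannian geodesics can branch. By Corollary \ref{cor:hilb}, a complete sub-Riemannian manifold in which minimizing geodesics branch satisfies no $\MCP(K,N)$ condition, for any reference measure of full support.
\end{example}

\subsection{Applications}

\begin{theorem}[Existence and uniqueness of the barycenter]\label{th:bary}
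Let $\ms\in\mathcal N(K,N,\kappa)$, and let $\Omega$ be a probability measure on $\pr_2(X)$ with finite variance. If $\Omega(\{\mu:\mu\ll\mm\})>0$, then $\Omega$ has exactly one Wasserstein barycenter.
\end{theorem}

\begin{proof}
A barycenter exists on every separable, locally compact geodesic space \cite[Theorem 2]{LL}. For uniqueness we follow \cite{KP} and \cite[\S4.2]{HLZ}. By \cite[Theorem 1.1]{CM}, on an essentially non-branching $\MCP(K,N)$ space the optimal plan from an absolutely continuous measure to any measure is unique and induced by a map. This applies to $X$ by Theorem \ref{th:stab}.

Let $\nu_1,\nu_2$ be barycenters and let $\nu=\frac12(\nu_1+\nu_2)$. Let $\pi^\mu_i$ be an optimal plan from $\mu$ to $\nu_i$. The plan $\frac12(\pi_1^\mu+\pi_2^\mu)$ shows that $W_2^2(\mu,\nu)\le\frac12\sum_iW_2^2(\mu,\nu_i)$. By minimality, equality holds for $\Omega$-a.e.\ $\mu$, and hence for some $\mu\ll\mm$. For this $\mu$ the averaged plan is optimal, so it is induced by a map. This forces $\pi_1^\mu=\pi_2^\mu$, and thus $\nu_1=\nu_2$.
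\end{proof}

For two marginals, \eqref{eq:NB} also gives estimates which need no absolute continuity. We define $\E(\nu|\mu,\mu')$ for measures by the same formula as for points, with $W_2$ in place of $\ds$. The second statement below is a form of Mather's shortening principle \cite[Chapter 8]{Villani}.

\begin{proposition}[H\"older estimates]
Let $\ms\in\mathcal N(K,N,\kappa)$, let $R>0$, and let $C,\alpha$ be as in \eqref{eq:NB}.
\begin{itemize}
\item[(i)] If the probability measures $\mu,\nu,\mu_1,\mu_2$ are concentrated on a set of diameter less than $R$, then
\[
W_2(\mu_1,\mu_2)\le C\big(\E(\nu|\mu,\mu_1)+\E(\nu|\mu,\mu_2)\big)^\alpha .
\]
\item[(ii)] Let $\mu_1,\mu_2$ be concentrated on a set of diameter less than $R/2$, and let $\bar\mu$ be any barycenter of $\frac12\delta_{\mu_1}+\frac12\delta_{\mu_2}$. Then every optimal plan from $\bar\mu$ to $\mu_i$ is induced by a map which is $\alpha$-H\"older on ${\rm supp}\,\bar\mu$, with constant $C(2R)^\alpha$.
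\end{itemize}
\end{proposition}

\begin{proof}
(i) Glue optimal plans from $\nu$ to $\mu,\mu_1,\mu_2$ into a law $\pi$ of $(z,x,y_1,y_2)$. Then $\int\E(z|x,y_i)\,\d\pi\le\E(\nu|\mu,\mu_i)$. We square \eqref{eq:NB}, integrate it against $\pi$, and use the concavity of $t\mapsto t^{2\alpha}$.

(ii) Glue optimal plans from $\bar\mu$ to $\mu_1,\mu_2$ into a law $\pi$ of $(z,x,y)$. Since $\E(\bar\mu|\mu_1,\mu_2)=0$, the law of $(x,y)$ is optimal, and $z$ is a midpoint of $x,y$ on the compact set ${\rm supp}\,\pi$. Take $(z,x,y)$ and $(z',x',y')$ in this set. Cyclical monotonicity gives $\ds^2(x,y)+\ds^2(x',y')\le\ds^2(x,y')+\ds^2(x',y)$. Hence
\[
\E(z|x,y')+\E(z|x',y)\le\E(z|x,y)+\E(z|x',y')\le2R\,\ds(z,z'),
\]
where we used $\E(z|x,y)=\E(z'|x',y')=0$. By \eqref{eq:NB}, both $\ds(y,y')$ and $\ds(x,x')$ are at most $C(2R\,\ds(z,z'))^\alpha$.
\end{proof}

\begin{remark}
The constants in Theorem \ref{th:main} cannot be chosen independently of $\kappa$, because smooth strongly convex norms on $\R^2$ can converge to $\|\cdot\|_\infty$. We make no claim that the exponent $\alpha$ is optimal. The theorem does not cover $N=\infty$, nor norms for which one of the two inequalities in \eqref{eq:ell} fails. We also leave open whether barycenters of three or more absolutely continuous measures are absolutely continuous on all spaces in $\mathcal N(K,N,\kappa)$.
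\end{remark}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}
\bibitem{AG} U. Abresch and D. Gromoll, \emph{On complete manifolds with nonnegative Ricci curvature}, J. Amer. Math. Soc. 3 (1990).
\bibitem{AC} M. Agueh and G. Carlier, \emph{Barycenters in the Wasserstein space}, SIAM J. Math. Anal. 43 (2011).
\bibitem{Ambrosio} L. Ambrosio, \emph{Calculus, heat flow and curvature-dimension bounds in metric measure spaces}, Proc. ICM 2018, Vol. I.
\bibitem{BB} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, EMS, 2011.
\bibitem{CH} F. Cavalletti and M. Huesmann, \emph{Existence and uniqueness of optimal transport maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).
\bibitem{CM} F. Cavalletti and A. Mondino, \emph{Optimal maps in essentially non-branching spaces}, Commun. Contemp. Math. 19 (2017).
\bibitem{Cheeger} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).
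\bibitem{CN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).
\bibitem{Deng} Q. Deng, \emph{H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to non-branching}, Geom. Topol. 29 (2025); arXiv:2009.07956.
\bibitem{Gigli} N. Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).
\bibitem{HK} P. Haj\l asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).
\bibitem{HL} B.-X. Han and D.-Y. Liu, \emph{On the geometry of Wasserstein barycenter II: Riemannian rigidity, essential non-branching, and Finsler models}, arXiv:2609.19564.
\bibitem{HLZ} B.-X. Han, D.-Y. Liu and Z.-N. Zhu, \emph{On the geometry of Wasserstein barycenter I}, arXiv:2412.01190.
\bibitem{Juillet} N. Juillet, \emph{Geometric inequalities and generalized Ricci bounds in the Heisenberg group}, Int. Math. Res. Not. (2009).
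\bibitem{KP} Y.-H. Kim and B. Pass, \emph{Wasserstein barycenters over Riemannian manifolds}, Adv. Math. 307 (2017).
\bibitem{LLP} E. Le Donne, D. Lu\v ci\'c and E. Pasqualetto, \emph{Universal infinitesimal Hilbertianity of sub-Riemannian manifolds}, Potential Anal. 59 (2023).
\bibitem{LL} T. Le Gouic and J.-M. Loubes, \emph{Existence and consistency of Wasserstein barycenters}, Probab. Theory Related Fields 168 (2017).
\bibitem{LV} J. Lott and C. Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. 169 (2009).
\bibitem{MR} T. Mietton and L. Rizzi, \emph{Branching geodesics in sub-Riemannian geometry}, Geom. Funct. Anal. 30 (2020).
\bibitem{Moser} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. 14 (1961).
\bibitem{Ohta} S. Ohta, \emph{On the measure contraction property of metric measure spaces}, Comment. Math. Helv. 82 (2007).
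\bibitem{OhtaF} S. Ohta, \emph{Finsler interpolation inequalities}, Calc. Var. Partial Differential Equations 36 (2009).
\bibitem{OS} S. Ohta and K.-T. Sturm, \emph{Heat flow on Finsler manifolds}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{Rajala} T. Rajala, \emph{Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm}, J. Funct. Anal. 263 (2012).
\bibitem{RS} T. Rajala and K.-T. Sturm, \emph{Non-branching geodesics and optimal maps in strong $\CD(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations 50 (2014).
\bibitem{vR} M.-K. von Renesse, \emph{On local Poincar\'e via transportation}, Math. Z. 259 (2008).
\bibitem{Sturm} K.-T. Sturm, \emph{On the geometry of metric measure spaces I, II}, Acta Math. 196 (2006).
\bibitem{Villani} C. Villani, \emph{Optimal transport, old and new}, Springer, 2009.
\end{thebibliography}

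\end{document}
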